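\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\BA}{\mathbb A}
\newcommand{\BH}{\mathbb H}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CL}{\mathcal L}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\bigboxplus}{\mathop{\boxplus}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Cuspidal Representations as Twisted Descents]
{Cuspidal Representations of Orthogonal and Unitary Groups as Twisted Automorphic Descents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F70; Secondary 22E50, 22E55}
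\keywords{Arthur parameters, Bessel periods, residual spectrum, twisted automorphic descent}

\begin{abstract}
Jiang and Zhang conjectured that every cuspidal representation with generic Arthur parameter of a special orthogonal or unitary group over a number field is a twisted automorphic descent. They deduced this from the local Gan--Gross--Prasad conjecture and from their Generic Summand Conjecture, which is still open. We prove their conjecture without this hypothesis. Moreover, every cuspidal representation of a smaller group that has a nonzero Bessel period with the given representation can serve as the twist. We also extend the construction to arbitrary Arthur parameters. The given representation then occurs exactly once in the cuspidal part of the descent, and is singled out there, up to local outer automorphisms, by its local Langlands parameters.
\end{abstract}

\maketitle
\tableofcontents

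\section{Introduction}

Let $F$ be a number field with adele ring $\BA$, and let $G(V)$ be the special orthogonal or unitary group of a quadratic or Hermitian space $V$. The endoscopic classification attaches a global Arthur parameter to each cuspidal representation $\pi$ of $G(V)(\BA)$. It does so through identities of characters, and gives no formula for the automorphic forms in $\pi$. Arthur and Schmid asked for a construction of these forms from the parameter.

For globally generic $\pi$, such a construction is the automorphic descent of Ginzburg, Rallis and Soudry \cite{GRS}. Jiang and Zhang \cite{JZ} introduced a twisted version, after a first case in \cite{JLXZ}. Its input is a generic parameter, viewed as an isobaric representation $\tau$, and a cuspidal representation $\sigma$, also with generic parameter, of a smaller group. The twisted descent $\CD(\tau;\sigma)$ is a Bessel--Fourier coefficient of a residue of the Eisenstein series induced from $\tau\otimes\sigma$. Their Main Conjecture \cite[Conjecture 6.7]{JZ} says that every $\pi$ with generic parameter is obtained in this way. Their main theorem \cite[Theorem 7.1]{JZ} derives it from two hypotheses. One is the local Gan--Gross--Prasad conjecture. The other is the Generic Summand Conjecture \cite[Conjecture 2.3]{JZ}, which predicts that a deepest nonzero Bessel module of $\pi$ has a summand with generic parameter.

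The first hypothesis is now a theorem (see Section \ref{sec-local}). As far as we know, the second has been treated only for the regular and subregular orbits \cite[Section 7]{JZ} and, by Wen \cite{Wen}, for totally definite orthogonal groups that are quasi-split at all finite places. Related constructions are the double descent of Ginzburg and Soudry \cite{GS}, which produces a whole packet at once, and the twisted descent to $\mathrm{GSpin}$ groups of Yan \cite{Yan}.

\subsection{Main results}
We assume that $G(V)$ is neither trivial nor the split torus $\SO_2$. If $G(V)$ is an even special orthogonal group, let $\pi_\star$ be the conjugate of $\pi$ by a rational isometry of determinant $-1$. Otherwise let $\pi_\star=\pi$. Put
\[
\pi^\sharp=\begin{cases}\pi&\text{if }\pi\cong\pi_\star,\\ \pi\oplus\pi_\star&\text{if }\pi\not\cong\pi_\star.\end{cases}
\]

\begin{thm}[Main Conjecture]\label{main}
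Let $\pi$ be a cuspidal representation of $G(V)$ with generic parameter $\phi_\tau$. Let $W\subset V$ be any non-degenerate hyperplane such that $G(W)$ is not the split $\SO_2$. Then $G(W)$ has a cuspidal representation $\sigma$ with generic parameter such that
\[
\CD(\tau;\sigma)\cong\pi^\sharp .
\]
There are infinitely many such $\sigma$ unless $G(W)$ is trivial. In particular, Conjecture 6.7 of \cite{JZ} is true.
\end{thm}

The genericity of the parameter of $\sigma$ is in fact unnecessary. We say that $\pi$ and $\sigma$ are \emph{linked} if they have a nonzero Bessel period. Every cuspidal $\pi$ is linked with a cuspidal $\sigma$ on a smaller group, for instance with any summand of a deepest nonzero Bessel module. In Section \ref{sec-descent} we define a twisted descent $\CD(\psi;\sigma)$ for any such $\sigma$ and any parameter $\psi$ of $\pi$. It is a space of functions on $G(V)(\BA)$ built from $\psi$ and $\sigma$ alone, and it is the descent of \cite{JZ} when both parameters are generic.

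\begin{thm}[Arbitrary Twists]\label{twists}
Let $\pi$ be a cuspidal representation of $G(V)$ with generic parameter $\phi$. Let $\sigma$ be a cuspidal representation of a smaller group, with any parameter, that is linked with $\pi$. Then $\CD(\phi;\sigma)$ is cuspidal and isomorphic to $\pi^\sharp$.
\end{thm}

Thus the construction also works at the first occurrence index, as intended in \cite{JZ}, whether or not the Generic Summand Conjecture holds. The next theorem concerns all parameters, which is the range of the Principle of Concrete Modules \cite[Principle 1.1]{JZ}.

\begin{thm}[Arbitrary Parameters]\label{general}
Let $\pi$ be a cuspidal representation of $G(V)$ with parameter $\psi$, and let $\sigma$ be a cuspidal representation of a smaller group that is linked with $\pi$.
\begin{enumerate}
\item The cuspidal part $\CD_\cusp(\psi;\sigma)$ of the descent is multiplicity free. Its summands are, up to isomorphism, exactly the cuspidal representations with parameter $\psi$ that are linked with $\sigma$. In particular, $\pi$ occurs in it once.
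\item If a summand $\pi'$ has the same Langlands parameter as $\pi$ at a place $v$, then $\pi'_v\cong\pi_v$ or $\pi'_v\cong\pi_{\star,v}$.
\end{enumerate}
\end{thm}

We also obtain new cases of the Generic Summand Conjecture, including all simple parameters and all anisotropic groups (Corollary \ref{gsc}). We do not prove that conjecture in general. Nor do we prove, for non-generic $\psi$, that $\CD(\psi;\sigma)$ is cuspidal or that its cuspidal part is $\pi^\sharp$.

\subsection{Ideas of the proofs}
If $\pi$ and $\sigma$ are linked, the zeta integrals of \cite{JZ} turn a pole of a quotient of $L$-functions into a pole of an Eisenstein series induced from $\sigma$. We take these poles one at a time, from right to left. Each residue is square-integrable and is again linked with $\pi$. A bound for Fourier coefficients at one unramified place then determines the parameter of the last residue. This uses only partial $L$-functions, and needs no normalized intertwining operators. Irreducibility comes from the local Gan--Gross--Prasad theory, as in \cite{JZ}, but applied to standard modules.

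For Theorem \ref{main} we must also find a twist with generic parameter. We look for it in the restriction of $\pi$ to a hyperplane, where a supercuspidal component of $\sigma$ can be prescribed. This is the Burger--Sarnak principle \cite{BS} in the form given by Prasad \cite{Pr}. For unitary groups, restriction to a hyperplane was used to produce nonzero periods in \cite{Zh} and \cite{BPLZZ}.

\subsection{Organization of the paper}
Section \ref{sec-ds} fixes notation and bounds the Bessel modules of a discrete representation. Sections \ref{sec-local} and \ref{sec-zeta} contain what we need about local Bessel functionals and global zeta integrals. The residues are constructed in Section \ref{sec-rec}. Theorems \ref{twists} and \ref{general} are proved in Section \ref{sec-descent}, and Theorem \ref{main} in Section \ref{sec-main}. Two technical proofs are given in the appendices.

\section{Discrete Spectrum and Bessel Modules}\label{sec-ds}

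\subsection{Groups and parameters}
Let $E$ be $F$ or a quadratic extension of $F$. A \emph{space} is a non-degenerate quadratic space if $E=F$, and a non-degenerate Hermitian space otherwise. The hyperbolic plane is denoted by $\BH$. Put $N(V)=\dim V-1$ if $V$ is a quadratic space of odd dimension, and $N(V)=\dim V$ otherwise. General linear groups are taken over $E$, and $|\cdot|=|\det|_{\BA_E}$. We write $[G]=G(F)\backslash G(\BA)$.

Automorphic forms are smooth and need not be $K$-finite. A \emph{discrete} (resp.\ \emph{cuspidal}) \emph{representation} is an irreducible space of square-integrable (resp.\ cuspidal) automorphic forms. When we speak of one, the group is understood not to be the split $\SO_2$. As in \cite{JZ}, we do not distinguish a cuspidal module from its closure in $L^2$.

Consider formal sums $\psi=\bigboxplus_{i=1}^r(\tau_i,b_i)$, where $\tau_i$ is a unitary cuspidal representation of $\GL_{a_i}$ and $b_i\geq1$. Put
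\[
\dim\psi=\sum_i a_ib_i,\qquad \psi^{\pm}=\bigboxplus_i\,(\tau_i,b_i\pm1),
\]
where pairs $(\tau,0)$ are discarded. The sum is \emph{generic} if all $b_i=1$; the empty sum is generic. The \emph{support} of $\psi$ is the multiset of the $\tau_i|\cdot|^y$ with $y=\frac{1-b_i}2,\frac{3-b_i}2,\dots,\frac{b_i-1}2$. Let $m_\psi(\tau,y)$ be the multiplicity of $\tau|\cdot|^y$ in the support. For $b\geq 1$ and $x\geq\frac12$ we have
\begin{gather}
\text{multiplicity of $(\tau,b)$ in $\psi$}=m_\psi(\tau,\tfrac{b-1}2)-m_\psi(\tau,\tfrac{b+1}2),\label{mult}\\
m_{\psi^-}(\tau,x-\tfrac12)=m_\psi(\tau,x).\label{minus}
\end{gather}
By \cite{JS}, the support is determined by its Satake parameters at almost all places.

The sum $\psi$ is a \emph{parameter of $G(V)$} if $\dim\psi=N(V)$, the pairs $(\tau_i,b_i)$ are distinct, and each $\tau_i$ is conjugate self-dual with the sign prescribed in \cite[Section 2.2]{JZ}. When $E=F$, the sign condition implies that $b_i\not\equiv\dim V\pmod 2$ whenever $a_i$ is odd.

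\begin{thm}[Endoscopic Classification]\label{class}
Let $\pi$ be a discrete representation of $G(V)$.
\begin{enumerate}
\item There is a unique parameter $\psi$ of $G(V)$ whose support gives the Satake parameters of $\pi$ at almost all places.
\item If $\psi$ is generic, then $\pi_v$ has Langlands parameter $\psi_v$ for every $v$.
\item If $\psi$ is generic and $G(V)$ is even orthogonal, the discrete multiplicities of the $\pi'$ with $\pi'_v\in\{\pi_v,\pi_{\star,v}\}$ for all $v$ add up to at most $2$.
\end{enumerate}
\end{thm}

Local parameters of even orthogonal groups are taken up to the outer automorphism. The theorem is due to Arthur \cite{A} and Mok \cite{Mok} for quasi-split groups, with the remaining inputs supplied by \cite{AGIKMS} and \cite{HD}. For pure inner forms see \cite{KMSW}, \cite{CZ} and \cite{Is}. Part (3) follows by Frobenius reciprocity from multiplicity one for $\mathrm O(V)$. We never use local Arthur packets of non-generic parameters.

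\subsection{Bessel modules}\label{sec-bessel}
A pair $W\subset V$ is \emph{relevant of depth $\ell$} if $V=W\oplus Ew\oplus\BH^\ell$ with $w$ anisotropic. Let $U_\ell$ be the unipotent radical of the stabilizer of a full isotropic flag of $\BH^\ell$. Let $\theta$ be the character of $[U_\ell]$ attached to $w$ in \cite[Section 2.4]{JZ}. The Bessel coefficient of an automorphic form $\varphi$ on $G(V)$ is
\[
\CF_W(\varphi)(h)=\int_{[U_\ell]}\varphi(uh)\theta(u)^{-1}\,du,\qquad h\in G(W)(\BA).
\]
Two discrete representations of $G(V)$ and $G(W)$, at least one of them cuspidal, are \emph{linked} if the absolutely convergent period
\[
\int_{[G(W)]}\CF_W(\varphi)(h)\,\overline{\varphi'(h)}\,dh
\]
is not identically zero on them.

This relation is unchanged if $\star$ is applied to either representation. Indeed, in the orthogonal case $\pm\mathrm O(W)$ preserves $(U_\ell,\theta)$, and an element of $\mathrm O(W)$ of determinant $-1$ acts by an inner automorphism on the odd group and by an outer one on the even group. The same holds for local Bessel functionals. By Witt's theorem, the relation therefore does not depend on the decomposition of $V$.

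We use the tower property in the following form. It is \cite[Theorem 7.3]{GRS}, whose proof by exchange of roots does not need the group to be quasi-split; compare \cite[Propositions 2.2 and 6.3]{JZ}.

\begin{prop}[Tower Property]\label{tower}
Let $\Pi$ be a module of automorphic forms on $G(V)$, let $W\subset V$ be relevant, and write $W=Z\oplus W'\oplus Z^*$ with $Z$ totally isotropic of dimension $d\geq1$. Suppose that, for every subspace $Z'\subset Z$ of dimension $0\leq p\leq d$, the constant terms of $\Pi$ along the stabilizer of $Z'$ are annihilated by $\CF_{W'}$, applied on the classical factor of the Levi subgroup. Then the constant term of $\CF_W(\Pi)$ along the stabilizer of $Z$ in $G(W)$ is zero.
\end{prop}

For a cuspidal $\pi$, the largest depth of a nonzero Bessel module $\CF_W(\pi)$ is the \emph{first occurrence index} $\ell_0$. At this depth, Proposition \ref{tower} shows that $\CF_W(\pi)$ is cuspidal, and also that $G(W)$ is not the split $\SO_2$. Hence $\pi$ is linked with a cuspidal representation of $G(W)$.

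\subsection{A bound for the depth}
The following argument is of the type used in \cite{MW87} and \cite[Chapter 5]{GRS}.

\begin{prop}\label{bound}
Let $\Sigma$ be a discrete representation of $G(Y)$ with parameter $\Psi$, and let $V\subset Y$ be relevant. If $\CF_V(\Sigma)\neq0$, then $\dim\Psi^-\leq N(V)$.
\end{prop}

\begin{proof}
Let $\kappa$ be the depth, write $\Psi=\bigboxplus(\tau_i,b_i)$, and put $k=\sum a_i=N(Y)-\dim\Psi^-$. We must show that $N(Y)-N(V)\leq k$. The left side is $2\kappa+1$, $2\kappa$ or $2\kappa+2$, according as $G(Y)$ is unitary, odd orthogonal or even orthogonal.

We first find a finite place $v$ at which $\Sigma_v$ is a constituent of the representation induced from a character of a parabolic subgroup $P$ stabilizing a flag with few graded pieces. Let $t$ be the number of pieces. In the unitary case take a split unramified place. Each Satake eigenvalue of $\tau_i$ gives a character of a block $\GL_{b_i}$, so $t=k$.

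In the orthogonal case take an unramified place at which $G(Y)$ splits and the central characters of all $\tau_i$ are trivial. The Satake parameter of $\tau_i$ consists of pairs $\chi,\chi^{-1}$, and of one further trivial character if $a_i$ is odd. Each pair gives a block $\GL_{b_i}$. The $b_i$ with $a_i$ odd have a common parity. Two of them, $b$ and $b'$, give one block $\GL_{(b+b')/2}$, with exponents $\frac{1-b'}2,\dots,\frac{b-1}2$. If $\dim Y$ is even, these $b_i$ are odd and so are even in number. Then $k$ is even and $t=k$. If $\dim Y$ is odd, at most one even $b$ is left over, and it gives the trivial character of $\SO_{b+1}$. Then $t\leq k+1$. In all cases it suffices to prove $2\kappa<t$. We may assume $\kappa\geq1$.

Since $\CF_V(\Sigma)\neq0$, the induced representation has nonzero $(U_\kappa,\theta)$-coinvariants. By \cite[Section 6]{BZ}, $\theta$ is then trivial on $U_\kappa\cap P'$ for some conjugate $P'$ of $P$. Let $Q$ be the parabolic subgroup with unipotent radical $U_\kappa$. Under the trace form, $\theta$ corresponds to an element $f$ of the Lie algebra which lowers the grading of $Q$ by one step and satisfies $f^{2\kappa}\neq0$. Thus
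\[
f\in(\mathfrak u_\kappa\cap\mathfrak p')^\perp=\mathfrak q+\mathfrak n',
\]
where $\mathfrak n'$ is the nilradical of $\mathfrak p'$. Take $X\in(f+\mathfrak q)\cap\mathfrak n'$. Then $X^t=0$. But $X^{2\kappa}$ and $f^{2\kappa}$ induce the same nonzero map from the first graded piece of the flag of $Q$ to the last. Hence $2\kappa<t$.
\end{proof}

\section{Local Bessel Functionals}\label{sec-local}

The space of Bessel functionals on a pair of irreducible local representations has dimension at most one (\cite{AGRS}, \cite{SZ}, \cite{GGP}, \cite{JSZ}). We need the following refinements.

\begin{thm}\label{lggp}
Consider a relevant pair over a $p$-adic field or over $\mathbb R$.
\begin{enumerate}
\item In the Vogan packet of a pair of tempered parameters, exactly one relevant pair of representations, up to $\star$, has a nonzero Bessel functional.
\item For $p$-adic orthogonal groups the same holds for generic parameters. If $\phi$ is the orthogonal and $\phi'$ the symplectic parameter, the distinguished member of the packet of $\phi$ corresponds to the character
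\[
a\mapsto\epsilon(\phi^a\otimes\phi')\det(\phi^a)(-1)^{\dim\phi'/2}
\]
of the component group. Here $\phi^a$ is the $(-1)$-eigenspace of $a$, and the labelling of the packet does not depend on $\phi'$.
\item The space of Bessel functionals on a pair of standard modules, reducible or not, has the same dimension as the one on the pair of tempered representations of classical groups from which they are induced.
\end{enumerate}
\end{thm}

Part (1) is proved in \cite{W}, \cite{BP} and \cite{Luo}, and Part (2) in \cite{W} and \cite{MW12}. Part (3) is \cite[Proposition 1.3]{MW12} and \cite[Section 9]{GI} over $p$-adic fields, and \cite[Theorem 1]{Ch} over $\mathbb R$. The next consequence is also used in \cite{CCW}.

\begin{cor}\label{unique}
Let $v$ be any place. Suppose that two irreducible representations of $G(V)(F_v)$ have the same Langlands parameter, and that both have a nonzero Bessel functional with one irreducible representation of $G(W)(F_v)$. Then they are isomorphic up to $\star$.
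\end{cor}

\begin{proof}
For complex groups and general linear groups the parameter determines the representation up to $\star$. In the other cases, pull the functionals back to the standard modules. By Parts (3) and (1), the two tempered representations of classical groups in the Langlands data agree up to $\star$. The rest of the Langlands data is determined by the parameter.
\end{proof}

\begin{prop}\label{super}
Let $\pi$ be a cuspidal representation of $G(V)$ with generic parameter $\phi=\bigboxplus(\tau_i,1)$. Let $W$ be a non-degenerate hyperplane such that $G(W)$ is neither trivial nor the split $\SO_2$. There are infinitely many finite places $v$, split in $E$ if $E\neq F$, such that:
\begin{enumerate}
\item $V$, $W$ and all $\tau_i$ are unramified at $v$;
\item the restriction of $\pi_v$ to $G(W)(F_v)$ has a supercuspidal quotient whose parameter is ramified and trivial on $\SL_2(\mathbb C)$.
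\end{enumerate}
\end{prop}

\begin{proof}
We consider only places satisfying (1) whose residue characteristic exceeds $\max(3,\dim V)$. If $E\neq F$, then $\pi_v$ is a generic representation of some $\GL_n(F_v)$. By \cite{JPSS}, every supercuspidal representation of $\GL_{n-1}(F_v)$ is a quotient of it, and we take a ramified one.

Let $E=F$ and $N(W)=2m$. Write $q$ for the size of the residue field, $\varpi$ for a uniformizer and $\omega$ for the unramified quadratic character of $F_v^\times$. We construct some irreducible representations of the Weil group of degree $2m$. Suppose $K/F_v$ has degree $2m$, $K_0\subset K$ has index two, and $\mu$ is a character of $K^\times$. Then $\Ind_K^{F_v}\mu$ is orthogonal if $\mu|_{K_0^\times}=1$, and symplectic if $\mu|_{K_0^\times}=\omega_{K/K_0}$.

First take $K$ unramified and $\mu$ tame, of order $q^m+1$ on the units. As $q$ has order $2m$ modulo $q^m+1$, the induced representation is irreducible. If $\mu(\varpi)=1$, it is orthogonal with determinant $\omega$. If $\mu(\varpi)=-1$, it is symplectic with conductor $2m$.

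Next take $K=F_v(\varpi^{1/2m})$ and $\mu$ of conductor $2$ extending $\omega_{K/K_0}$. Such a $\mu$ exists because $1+\mathfrak p_{K_0}\subset1+\mathfrak p_K^2$. The induced representation is symplectic with conductor $2m+1$. It has Swan conductor $1$ and no vector fixed by wild inertia, so it is irreducible.

The parameter $\phi_v$ is generic \cite[Section 3.1]{JZ} and is a sum of unramified characters. Suppose $\dim V$ is odd. Then the component group of $\phi_v$ is trivial, so the Vogan packet is $\{\pi_v\}$. If $G(W)$ is not split at $v$, which we arrange when $m=1$, let $\phi'$ be the orthogonal representation above. Otherwise let $\phi'$ be the sum of two such representations, of degrees $2$ and $2m-2$. For $m=2$ we use $\mu$ and $\mu^2$, so that the summands are inequivalent.

Suppose $\dim V$ is even. The component group of $\phi_v$ is trivial, or is generated by an element $a$ of order two with $\phi_v^a=1\oplus\omega$. The character in Theorem \ref{lggp}(2) takes $a$ to $\epsilon(\phi')\epsilon(\phi'\otimes\omega)=(-1)^{c}$, where $c$ is the conductor of $\phi'$. Our two symplectic representations give both signs. So $\pi_v$ is the distinguished member for one of them, which we call $\phi'$.

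In both cases $\pi_v$ belongs to the distinguished pair for $(\phi_v,\phi')$. By Witt cancellation, its partner is a representation of $G(W)(F_v)$. The partner is supercuspidal because $\phi'$ is discrete and trivial on $\SL_2(\mathbb C)$ (M\oe glin; see \cite{Xu}). Its contragredient is the required quotient.
\end{proof}

\section{Poles of Global Zeta Integrals}\label{sec-zeta}

Let $V$ and $Y$ form a relevant pair, in either order. Let $\pi$ be a cuspidal representation of $G(V)$ and $\Sigma$ a discrete representation of $G(Y)$. Let $\tau$ be an isobaric sum of distinct unitary cuspidal representations, of total degree $a$, with $\dim Y+2a>\dim V$. Then $V\subset Y\oplus\BH^a$ is relevant. Let $E(f,s)$ be the Eisenstein series on $G(Y\oplus\BH^a)$ induced from $\tau|\cdot|^s\otimes\Sigma$, and put
\[
\CZ(s,f,\varphi)=\int_{[G(V)]}\CF_V(E(f,s))(g)\,\overline{\varphi(g)}\,dg,\qquad\varphi\in\pi .
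\]

\begin{thm}[{\cite[Section 4]{JZ}}]\label{zeta}
If $\pi$ and $\Sigma$ are not linked, then $\CZ(s,f,\varphi)$ vanishes identically. If they are linked, then for factorizable data, a large finite set $S$ of places and $\mathrm{Re}(s)$ large,
\[
\CZ(s,f,\varphi)=\CL^S(s,\tau)\prod_{v\in S}\CZ_v(s),\qquad
\CL^S(s,\tau)=\frac{L^S(s+\frac12,\tau\times\pi^\vee)}{L^S(s+1,\tau\times\Sigma^\vee)\,L^S(2s+1,\tau,\varrho)} .
\]
Here $\varrho$ is the exterior square, the symmetric square or an Asai representation, and $\CZ_v$ is the local integral \eqref{localzeta}.
\end{thm}

These are Corollaries 4.4 and 4.6 and Theorems 4.5, 4.7 and 4.8 of \cite{JZ}, which build on \cite{GPSR}, \cite{JZ14} and \cite{So}. We have written them for the Hermitian pairing. The representation $\Sigma$ is not required to be cuspidal there. The unramified computation is local, and generic parameters enter \cite[Section 4.6]{JZ} to define ramified $L$-factors, which we do not use. The outer twist of $\Sigma$ in \cite{JZ} is immaterial by Section \ref{sec-bessel}.

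\begin{prop}\label{pole}
Suppose that $\pi$ and $\Sigma$ are linked and that $\CL^S(s,\tau)$ has a pole at $s_0$ for all large $S$. Then $\CZ(s,f,\varphi)$ has a pole at $s_0$ for some $\varphi$ and some $K$-finite standard section $f$.
\end{prop}

This is proved in Appendix \ref{appA}.

\section{Residues and Reciprocal Non-vanishing}\label{sec-rec}

\subsection{Residues of Eisenstein series}
The next statement is close to results of M\oe glin \cite{M}. We need it for all pure inner forms, and prove it in Appendix \ref{appB} from Theorem \ref{class}(1).

\begin{prop}\label{residue}
Let $\Sigma$ be a discrete representation of $G(Y)$ with parameter $\Psi$. Let $\tau$ be a conjugate self-dual cuspidal representation and $b\geq1$ an integer such that $(\tau,b+1)$ does not occur in $\Psi$. Suppose that the Eisenstein series induced from $\tau|\cdot|^s\otimes\Sigma$ has a pole at $s=b/2$. Then the pole is simple and the residues are square-integrable. The pair $(\tau,b-1)$ occurs in $\Psi$ if $b>1$, and the parameter of the residues is obtained from $\Psi$ by replacing $(\tau,b-1)$ with $(\tau,b+1)$.
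\end{prop}

We denote the space of these residues by $R_{\tau,b}(\Sigma)$; it is zero if there is no pole. The notation extends additively to sums of discrete representations with the same parameter.

\subsection{Non-vanishing of Bessel periods}
Let $\pi$ and $\Sigma$ be as in Section \ref{sec-zeta}, with parameters $\psi=\bigboxplus_{i=1}^r(\tau_i,b_i)$ and $\Psi$. Put
\[
n(\tau,y)=m_\psi(\tau,y-\tfrac12)-m_\Psi(\tau,y),\qquad y\in\tfrac12\mathbb Z .
\]
For any cuspidal $\tau$ we then have
\begin{equation}\label{ratio}
\frac{L^S(s+\frac12,\tau\times\pi^\vee)}{L^S(s+1,\tau\times\Sigma^\vee)}
=\prod_{\tau',y}L^S(s+1-y,\tau\times\tau'^\vee)^{n(\tau',y)} .
\end{equation}

\begin{prop}\label{step}
Suppose that $\pi$ and $\Sigma$ are linked. Suppose that $n(\tau,x)>0$ with $x>0$, and that $n(\tau',y)\leq0$ for all $\tau'$ and all $y>x$. Put $b=2x$. Then $n(\tau,x)=1$, the pair $(\tau,b)$ occurs in $\psi$, the pair $(\tau,b+1)$ does not occur in $\Psi$, and some irreducible summand of $R_{\tau,b}(\Sigma)$ is linked with $\pi$.
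\end{prop}

\begin{proof}
By \eqref{mult}, the positive integer $n(\tau,x)-n(\tau,x+1)$ is the multiplicity of $(\tau,b)$ in $\psi$ minus that of $(\tau,b+1)$ in $\Psi$. Both multiplicities are $0$ or $1$. This gives the first three assertions, so Proposition \ref{residue} applies.

We recall the behavior of $L^S(s,\tau\times\tau'^\vee)$ at real points (\cite{JS}, \cite{Sh}, \cite{MW89}). For $s\geq1$ it is finite and nonzero, except for a simple pole at $s=1$ when $\tau'\cong\tau$. For $s<1$ it is holomorphic, since a pole of the complete $L$-function at $s=0$ is cancelled on removing a local factor.

Now evaluate \eqref{ratio} at $s=x$. The factor of $(\tau,x)$ has a pole. The other factors with $y\leq x$ are finite and nonzero. Those with $y>x$ are non-positive powers of holomorphic functions, so they do not vanish. The Euler product $L^S(2s+1,\tau,\varrho)$ converges absolutely, as $2x+1\geq2$. Hence $\CL^S(s,\tau)$ has a pole at $s=x$.

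The degree of $\tau$ may be too small for Theorem \ref{zeta}. We therefore take a unitary cuspidal $\rho$ whose degree exceeds both $\dim V$ and the degree of $\tau$, and put $\tau_u=\rho|\cdot|^{iu}\boxplus\tau$ for $u\in\mathbb R$. For $u$ outside a countable set, $\CL^S(s,\tau_u)/\CL^S(s,\tau)$ is finite and nonzero at $s=x$ for all $S$.

Let $E(f;t,s)$ be the Eisenstein series induced from $\rho|\cdot|^t\otimes\tau|\cdot|^s\otimes\Sigma$, with $f$ standard and $K$-finite. For $\mathrm{Re}(t)$ large, induction in stages shows that $(s-x)E(f;t,s)$ is holomorphic at $s=x$. Its value there is an Eisenstein series $E'(t)$ induced from $\rho|\cdot|^t\otimes R_{\tau,b}(\Sigma)$. The singularities of $E(f;t,s)$ lie on a locally finite set of hyperplanes, and the sections $f$ form a space of countable dimension. So, for $u$ outside a countable set and for all $f$,
\[
\lim_{s\to x}\,(s-x)E(f;s+iu,s)=E'(x+iu).
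\]

The series $E(f;s+iu,s)$ is the one induced from $\tau_u|\cdot|^s\otimes\Sigma$. By Proposition \ref{pole}, $\CF_V(E'(x+iu))$ is not orthogonal to $\pi$ for some $f$. Thus the zeta integral for $\pi$, $\rho$ and some irreducible summand of $R_{\tau,b}(\Sigma)$ is not identically zero. By Theorem \ref{zeta}, this summand is linked with $\pi$.
\end{proof}

Let $I=\{i: n(\tau_i,b_i/2)>0\}$. Fix an enumeration $i_1,\dots,i_p$ of $I$ with $b_{i_1}\geq\dots\geq b_{i_p}$, and put $a_I=\sum_{i\in I}a_i$. These data depend only on $\psi$ and $\Psi$. The following theorem extends the main implication of \cite[Theorem 5.3]{JZ}.

\begin{thm}[Reciprocal Non-vanishing]\label{recip}
Suppose that $\pi$ and $\Sigma$ are linked. Then there is a generic $\phi_0$ with
\begin{equation}\label{shape}
\Psi=\bigboxplus_{i\in I}\,(\tau_i,b_i-1)\ \boxplus\ \bigboxplus_{i\notin I}\,(\tau_i,b_i+1)\ \boxplus\ \phi_0 ,
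\end{equation}
and $\dim Y+2a_I>\dim V$. The iterated residue
\[
\CE(\psi;\Sigma)=R_{\tau_{i_p},b_{i_p}}\cdots R_{\tau_{i_1},b_{i_1}}(\Sigma)
\]
on $G(Y\oplus\BH^{a_I})$ is square-integrable with parameter $\psi^+\boxplus\phi_0$, and it has an irreducible summand that is linked with $\pi$.
\end{thm}

The shape \eqref{shape} is the relevance condition of Gan, Gross and Prasad \cite{GGP20}.

\begin{proof}
Apply Proposition \ref{step} repeatedly, each time replacing $\Sigma$ by a summand of the residue that is linked with $\pi$. A step adds $\tau|\cdot|^{\pm x}$ to the support. So it lowers $n(\tau,x)$ from $1$ to $0$ and changes no other $n(\tau',y)$ with $y>0$. The steps are therefore indexed by $I$, and they can be taken in the chosen order.

Let $\Psi'$ be the last parameter. For it, $n(\tau,y)\leq0$ for all $y>0$. By \eqref{minus} and the symmetry of supports under $y\mapsto-y$, the support of $\psi$ is contained in that of $(\Psi')^-$. Hence
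\[
0<N(V)\leq\dim(\Psi')^-<\dim\Psi'=N(Y)+2a_I ,
\]
which gives $\dim Y+2a_I>\dim V$. Since the last representation is linked with $\pi$, Proposition \ref{bound} gives $\dim(\Psi')^-\leq N(V)$. Therefore $(\Psi')^-=\psi$, that is, $\Psi'=\psi^+\boxplus\phi_0$ with $\phi_0$ generic. Undoing the steps by Proposition \ref{residue} gives \eqref{shape}.
\end{proof}

\section{Twisted Descents for Arbitrary Parameters}\label{sec-descent}

\subsection{The construction}
Let $W\subset V$ be relevant. Let $\pi$ and $\sigma$ be linked cuspidal representations of $G(V)$ and $G(W)$, and let $\psi$ be the parameter of $\pi$. By Theorem \ref{recip}, the pair $V\subset W\oplus\BH^{a_I}$ is relevant. We define the \emph{twisted automorphic descent}
\[
\CD(\psi;\sigma)=\CF_V\big(\CE(\psi;\sigma)\big).
\]
It consists of functions of uniform moderate growth on $[G(V)]$. Its \emph{cuspidal part} $\CD_\cusp(\psi;\sigma)$ is the orthogonal complement, in the cuspidal spectrum, of the cusp forms that are orthogonal to $\CD(\psi;\sigma)$.

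By induction in stages, $\CE(\psi;\sigma)$ is spanned by iterated residues of the cuspidal Eisenstein series $E(f,\underline s)$ induced from
\[
\Big(\bigotimes_{i\in I}\tau_i|\cdot|^{s_i}\Big)\otimes\sigma .
\]

\begin{proof}[Proof of Theorem \ref{general}]
Let $\pi'$ be a cuspidal representation of $G(V)$. We claim that $\pi'$ is not orthogonal to $\CD(\psi;\sigma)$ if and only if it has parameter $\psi$ and is linked with $\sigma$. The ``if'' part is Theorem \ref{recip} for $(\pi',\sigma)$.

Conversely, suppose that $\pi'$ is not orthogonal to $\CD(\psi;\sigma)$. Then the pairing of $\CF_V(E(f,\underline s))$ with some vector of $\pi'$ is a nonzero meromorphic function of $\underline s$. It remains nonzero on a line $s_j=s+\sqrt{-1}\,u_j$ with the $u_j$ real and in general position. On this line it is the zeta integral for $\bigboxplus_{j\in I}\tau_j|\cdot|^{\sqrt{-1}\,u_j}$. By Theorem \ref{zeta}, $\pi'$ is linked with $\sigma$.

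Also, $\pi'$ is linked with a summand $\Sigma$ of $\CE(\psi;\sigma)$, whose parameter $\Psi$ satisfies $\Psi^-=\psi$. Apply Theorem \ref{recip} to $(\pi',\Sigma)$. Each step would increase $\dim\Psi^-$, whose initial and final values are both $N(V)$. So there are no steps, and the parameter of $\pi'$ is $\Psi^-=\psi$. This proves the claim.

Now fix an isomorphism class $\pi'$. The period with $\sigma$ is a linear map from the space of cuspidal embeddings of $\pi'$ to the space of adelic Bessel functionals, which has dimension at most one. By the claim, an embedding in the kernel has image orthogonal to $\CD(\psi;\sigma)$. Hence $\pi'$ occurs at most once in $\CD_\cusp(\psi;\sigma)$. This proves Part (1). Part (2) follows from Part (1) and Corollary \ref{unique}.
\end{proof}

\subsection{Generic parameters}
Suppose now that $\psi=\phi=\bigboxplus_{i=1}^r(\tau_i,1)$, and let $\tau=\tau_1\boxplus\dots\boxplus\tau_r$. By \eqref{shape}, the parameter of $\sigma$ is
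\begin{equation}\label{shape2}
\bigboxplus_{i\notin I}\,(\tau_i,2)\ \boxplus\ \phi_0 .
\end{equation}
It is generic if and only if $I=\{1,\dots,r\}$.

\begin{prop}\label{cuspidal}
The descent $\CD(\phi;\sigma)$ is cuspidal. If $\sigma$ has generic parameter, it is the twisted descent $\CD(\tau;\sigma)$ of \cite[Section 6.2]{JZ}.
\end{prop}

\begin{proof}
We work near $\underline s=(\frac12,\dots,\frac12)$. The singularities of $E(f,\underline s)$ are those of the intertwining operators $M(w,\underline s)$ in its constant terms \cite[IV.1]{MW95}. Each $M(w,\underline s)$ is a product of rank one operators in the variables $s_i-s_j$, $s_i+s_j$ and $s_i$, each variable occurring at most once. Those of the first kind are holomorphic on the unitary axis. Those of the second kind are holomorphic by \cite{MW89}, since the $\tau_i$ are distinct and conjugate self-dual. The operator in $s_i$ has at most a simple pole, and it occurs only if $w$ changes the sign of $s_i$.

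It follows that $\prod_{i\in I}(s_i-\frac12)E(f,\underline s)$ is holomorphic at our point, and that its values form $\CE(\phi;\sigma)$. If $I=\{1,\dots,r\}$, restriction to the diagonal identifies this space with the residual representation $\CE_{\tau\otimes\sigma}$ of \cite{JZ}. This proves the second assertion.

It also follows that only the $w$ that change all signs contribute to the constant terms of $\CE(\phi;\sigma)$. So all its cuspidal exponents are $(-\frac12,\dots,-\frac12)$. Consider its constant term along the stabilizer of an isotropic subspace of dimension $p\geq0$. By Langlands' criterion \cite[I.4.11]{MW95}, this is square-integrable on the classical factor of the Levi subgroup. The parameters $\Psi_J$ that occur there are obtained from $\phi^+\boxplus\phi_0$ by deleting the $(\tau_i,2)$ with $i$ in a set $J\subset I$ such that $\sum_{i\in J}a_i=p$. In particular $\dim\Psi_J^-=N(V)-p$.

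Write $V=Z\oplus V'\oplus Z^*$ with $\dim Z=d\geq1$. For $p\leq d$ we have $N(V)-p>N(V)-2d=N(V')$. By Proposition \ref{bound}, $\CF_{V'}$ annihilates the constant terms just described. Proposition \ref{tower} now shows that $\CD(\phi;\sigma)$ is cuspidal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{twists}]
Cuspidal functions of uniform moderate growth are rapidly decreasing, so $\CD(\phi;\sigma)=\CD_\cusp(\phi;\sigma)$. Both $\pi$ and $\pi_\star$ are linked with $\sigma$. By Theorem \ref{general}(1), the descent is multiplicity free and contains $\pi^\sharp$. By Theorems \ref{class}(2) and \ref{general}(2), every summand $\pi'$ satisfies $\pi'_v\in\{\pi_v,\pi_{\star,v}\}$ for all $v$. If $\pi\cong\pi_\star$, this gives $\pi'\cong\pi$. If $\pi\not\cong\pi_\star$, these two representations exhaust the bound in Theorem \ref{class}(3), so $\pi'$ is isomorphic to one of them.
\end{proof}

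\section{Proof of the Main Conjecture}\label{sec-main}

\subsection{Generic summands on a hyperplane}

\begin{thm}\label{hyper}
Let $\pi$ and $W$ be as in Proposition \ref{super}. Then $\pi$ is linked with infinitely many cuspidal representations of $G(W)$ with generic parameter.
\end{thm}

\begin{proof}
Put $G=G(V)$ and $H=G(W)$. Choose a place $v$ and a supercuspidal quotient of $\pi_v|_{H(F_v)}$ as in Proposition \ref{super}. Let $e$ be the projector onto its Bernstein component, so that $e\pi_v\neq0$.

We first follow \cite{Pr}. Take a nonzero $\varphi\in e\pi_v\otimes\pi^v$. The group $G$ is rational, by the Cayley transform, so $G(F)$ is dense in $G(F_v)$. Hence $G(F)G(\BA^v)$ is dense in $G(\BA)$, and $\varphi$ does not vanish identically on $G(\BA^v)$. After a translation by $G(\BA^v)$ we may assume that $\varphi(1)\neq0$. Then $\varphi|_{[H]}$ is a nonzero bounded function. Its constant terms vanish, because $e\pi_v$ has no nonzero proper Jacquet modules. So it pairs non-trivially with a cuspidal representation $\sigma$ of $H$, and $\sigma_v$ lies in the chosen component. In particular, $\sigma_v$ is supercuspidal, with a ramified parameter that is trivial on $\SL_2(\mathbb C)$.

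Suppose that the parameter \eqref{shape2} of $\sigma$ contains some $(\tau_j,2)$. The intertwining operator in the constant term of the Eisenstein series induced from $\tau_j|\cdot|^s\otimes\sigma$ is the product of the local operators at $S$ and of
\[
\frac{L^S(s,\tau_j\times\sigma^\vee)\,L^S(2s,\tau_j,\varrho)}{L^S(s+1,\tau_j\times\sigma^\vee)\,L^S(2s+1,\tau_j,\varrho)} .
\]
By \eqref{shape2}, this quotient has a pole at $s=\frac32$, coming from $L^S(s-\frac12,\tau_j\times\tau_j^\vee)$; all other factors are finite and nonzero. An unnormalized local operator has no zeros, as one sees on sections supported in the big cell. So the Eisenstein series has a pole at $s=\frac32$. By Proposition \ref{residue} with $b=3$, its residues are square-integrable. Hence
\[
I_v(s)=\Ind(\tau_{j,v}|\cdot|^s\otimes\sigma_v)
\]
has a unitarizable irreducible quotient at $s=\frac32$.

The representation $\tau_{j,v}$ is irreducibly induced from unramified characters with exponents in $(-\frac12,\frac12)$. So for real $s\geq\frac32$, the representation $I_v(s)$ is a standard module with all exponents greater than $1$. Factor its intertwining operator into operators of rank one. Those on $\GL_2$ involve two characters whose exponents differ by more than $2$. The others involve $\sigma_v$ and a character with exponent greater than $1$ in absolute value. The reducibility points in the latter situation have absolute value at most $1$, because the parameter of $\sigma_v$ is trivial on $\SL_2(\mathbb C)$ (see \cite{Xu} for orthogonal groups). All these operators are therefore isomorphisms. Thus $I_v(s)$ equals its Langlands quotient and is irreducible for all $s\geq\frac32$.

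As $\tau_j$ is conjugate self-dual, the intertwining operator gives a continuous family of non-degenerate invariant Hermitian forms on these representations. The form is definite at $s=\frac32$, hence for all $s\geq\frac32$. This is impossible, since $I_v(s)$ has unbounded matrix coefficients for large $s$. So $\sigma$ has generic parameter.

Finally, $\sigma$ is ramified at $v$, and there are infinitely many choices for $v$. We therefore obtain infinitely many $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $G(W)$ is trivial, let $\sigma$ be its trivial representation, which is linked with $\pi$. Otherwise take any $\sigma$ given by Theorem \ref{hyper}. Proposition \ref{cuspidal} and Theorem \ref{twists} give
\[
\CD(\tau;\sigma)=\CD(\phi_\tau;\sigma)\cong\pi^\sharp .
\]
A hyperplane $W$ as in the theorem always exists, since a ternary quadratic space contains anisotropic planes.
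\end{proof}

\subsection{On the Generic Summand Conjecture}

\begin{cor}\label{gsc}
Let $\pi$ be a cuspidal representation of $G(V)$ with generic parameter $\bigboxplus_{i=1}^r(\tau_i,1)$, and let $\CF_W(\pi)$ be a nonzero Bessel module of depth $\ell_0$. Conjecture 2.3 of \cite{JZ} holds for $\pi$ in each of the following cases:
\begin{enumerate}
\item $\ell_0=0$, in particular if $V$ is anisotropic;
\item $N(W)<2\min_ia_i$, in particular if $r=1$.
\end{enumerate}
In the second case every summand of $\CF_W(\pi)$ has generic parameter.
\end{cor}

\begin{proof}
The first case is Theorem \ref{hyper}. In the second case the parameter \eqref{shape2}, which has dimension $N(W)$, is too small to contain any $(\tau_i,2)$.
\end{proof}

\appendix

\section{On Local Zeta Integrals}\label{appA}

We prove Proposition \ref{pole} by the method of \cite[Appendix A]{JZ}, using sections supported in the open orbit. All groups are taken over $F_v$.

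Let $P$ be the inducing parabolic subgroup and $R=G(V)\ltimes U_\kappa$ the Bessel subgroup of $G(Y\oplus\BH^a)$. Let $P\gamma R$ be the open double coset, and put $R_0=R\cap\gamma^{-1}P\gamma$. The local integrals of \cite[Sections 4.4 and 4.5]{JZ} have the form
\begin{equation}\label{localzeta}
\CZ_v(s)=\int_{R_1\backslash R}\beta\big(\lambda(f_s(\gamma r)),\pi_v(r)\varphi_v\big)\,\theta(r)^{-1}\,dr .
\end{equation}
Here $\lambda$ is a Whittaker functional on $\tau_v$, so that $\lambda(f_s(\cdot))\in\Sigma_v$, and $\beta$ is a nonzero continuous Bessel form on $\Sigma_v\times\pi_v$. If $V\subset Y$, then $R_1=R_0$. If $Y\subset V$ has depth $\ell$, then $\ell<a$ and $R_1\backslash R_0=Z_\ell\backslash\GL_\ell$. Here $Z_\ell$ is the maximal unipotent subgroup, and $\gamma$ carries $\GL_\ell$ to the upper left corner of $\GL_a$.

Choose $y\in\Sigma_v$ and $\varphi_v$ with $\beta(y,\varphi_v)\neq0$. Let $\Omega\subset R$ be a local section of $R\to R_0\backslash R$ through $1$, and let $\alpha\in C_c^\infty(\Omega)$. The Kirillov model of $\tau_v$ contains all smooth equivariant functions that have compact support modulo $Z_a$ (see \cite{BZ} at finite places and \cite{Ja} at infinite places). So we may choose $\xi\in\tau_v$ whose Whittaker function restricts to any prescribed smooth equivariant function on $\GL_\ell$ with compact support modulo $Z_\ell$. If $V\subset Y$, we only require $\lambda(\xi)\neq0$.

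Let $f_s$ be the smooth holomorphic section supported in $P\gamma\Omega$ with
\[
f_s(\gamma r)=\alpha(r)\,\xi\otimes y\qquad(r\in\Omega).
\]
The integrand in \eqref{localzeta} now has compact support independent of $s$, so $\CZ_v(s)$ is entire. Let $\alpha$ and the restricted Whittaker function approach the Dirac measures at $1$. Then $\CZ_v(s_0)$ tends to a nonzero multiple of $\beta(y,\varphi_v)$. We can therefore arrange that $\CZ_v(s_0)\neq0$ for every $v\in S$.

By Theorem \ref{zeta}, the global integral then has a pole at $s_0$ for a smooth holomorphic section. The Eisenstein series is a meromorphic family of continuous operators on the smooth induced representation \cite{La}. By density, the pole also occurs for a $K$-finite standard section. \qed

\section{On Square-integrability of Residues}\label{appB}

We prove Proposition \ref{residue}, beginning with some general remarks on cuspidal exponents.

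Let $\Phi$ be an automorphic form on a classical group. Consider a flag of isotropic subspaces with Levi subgroup $\GL_{d_1}\times\dots\times\GL_{d_t}\times G(Y_0)$, where $G(Y_0)$ is not the split $\SO_2$. Suppose that $\rho_1|\cdot|^{x_1}\otimes\dots\otimes\rho_t|\cdot|^{x_t}\otimes\sigma_0$ occurs in the cuspidal component of the normalized constant term of $\Phi$, possibly with logarithmic factors. Here the $\rho_i$ are unitary and the $x_i$ are real. We call $(\rho_1|\cdot|^{x_1},\dots,\rho_t|\cdot|^{x_t})$ a \emph{word} of $\Phi$. The \emph{slope} of its initial part of length $j\geq1$ is
\[
\frac{d_1x_1+\dots+d_jx_j}{d_1+\dots+d_j}.
\]
We use the same terms for forms on $\GL_n$.

By Langlands' criterion \cite[I.4.11]{MW95}, $\Phi$ is square-integrable if and only if all initial parts of its words have negative slope. This includes split even orthogonal groups, since we use both families of maximal isotropic subspaces. A \emph{segment} is a word $(\rho|\cdot|^y,\rho|\cdot|^{y+1},\dots,\rho|\cdot|^z)$. By \cite{MW89}, the words of the discrete spectrum of $\GL_n$ are segments. We claim:

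\smallskip
$(*)$ \emph{If $c$ is the largest slope of an initial part of a word of $\Phi$, then some word of $\Phi$ begins with a segment of slope $c$.}
\smallskip

Indeed, choose an initial part of slope $c$ with the least total degree $n$. Take the part of the corresponding constant term on which the center of $\GL_n$ has real exponent $c$. On $\GL_n$, the proper initial parts of its words have slope less than $c$. Up to logarithmic factors it is therefore square-integrable modulo the center of $\GL_n$, which proves $(*)$.

The argument can be repeated on the other factor of the Levi subgroup, where all initial slopes are at most $c$. In particular:

\smallskip
$(**)$ \emph{A nonzero automorphic form on $\GL_n$ has a word that is a concatenation of segments of non-increasing slopes.}
\smallskip

Now put $x=b/2$, and let $\Phi$ be the coefficient of a negative power of $s-x$ in the Eisenstein series. We use the constant term formula for Eisenstein series with non-cuspidal data \cite[Section 6]{BL}. It shows that every word of $\Phi$ is obtained by inserting one letter, $\tau|\cdot|^{x}$ or $\tau|\cdot|^{-x}$, into a word of $\Sigma$.

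Suppose that $\Phi$ is not square-integrable. By $(*)$, a word of $\Phi$ begins with a segment $\Delta$ of the largest slope $c\geq0$. The initial parts of words of $\Sigma$ have negative slope, so $\Delta$ contains the inserted letter, and this letter is $\tau|\cdot|^x$. Thus
\[
\Delta=(\tau|\cdot|^y,\dots,\tau|\cdot|^z),\qquad y\leq x\leq z,\qquad y+z\geq0,
\]
and a word of $\Sigma$ begins with $\Delta$ with the letter $\tau|\cdot|^x$ removed. There are three cases.

\emph{Case $z>x$.} A constant term of $\Sigma$ has a nonzero component whose cuspidal support on a factor $\GL_n$ consists of these remaining letters. Apply $(**)$ to it. The segment containing $\tau|\cdot|^z$ has all exponents greater than $x$. So the first segment has positive slope. This contradicts the square-integrability of $\Sigma$.

\emph{Case $y=z=x$.} Near $s=x$, the only term in the constant term formula whose first letter has positive exponent is the one attached to the identity of the Weyl group. This term is holomorphic in $s$, so it does not contribute to $\Phi$. This is a contradiction.

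\emph{Case $y<z=x$.} The segment from $y$ to $x-1$ has negative slope, so $y+x-1<0\leq y+x$. As $y+x$ is an integer, $y=-x$ and $c=0$. We keep applying $(*)$ to the classical factor, splitting off segments of slope zero, until all initial slopes are negative. The remaining group is not the split $\SO_2$, whose two isotropic lines give opposite slopes. So the remaining form is square-integrable.

By Theorem \ref{class}(1), the Satake parameters of $\Phi$ are then those of a formal sum $\Psi'$ of pairs $(\rho,b')$. In $\Psi'$ the pair $(\tau,b+1)$ occurs at least twice, once from $\Delta$ and once from its conjugate dual. On the other hand, the support of $\Psi'$ is that of $\Psi$ together with $\tau|\cdot|^{\pm x}$. By \eqref{mult} and the hypothesis on $\Psi$, the pair $(\tau,b+1)$ occurs exactly once in $\Psi'$. This is again a contradiction.

Hence all polar coefficients are square-integrable. The Casimir operator $C$ acts on the induced representation by a quadratic polynomial $\nu(s)$ that is real on the imaginary axis. So $\nu'(x)\neq0$. If the pole had order at least two, the two leading coefficients $\Phi_0\neq0$ and $\Phi_1$ would satisfy
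\[
(C-\nu(x))\Phi_0=0,\qquad (C-\nu(x))\Phi_1=\nu'(x)\Phi_0 .
\]
This is impossible, as $C$ acts semisimply on square-integrable automorphic forms. Thus the pole is simple.

Finally, the parameter of the residues has the support of $\Psi$ together with $\tau|\cdot|^{\pm x}$. By \eqref{mult}, the multiplicity of $(\tau,b+1)$ rises by one, that of $(\tau,b-1)$ drops by one if $b>1$, and no other multiplicity changes. \qed

\end{document}
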